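\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\hthree}{{\mathbb H}^3}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}
\newcommand{\bs}{{\bf s}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}[1]{\nopagebreak\hfill{\tiny\fbox{\ref{#1}}}\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

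\title{Uniform Dehn surgery on arbitrary hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Dehn surgery theorem for every complete, orientable hyperbolic 3-manifold, tame or not. Any collection of rank two cusps can be filled if each slope is longer than a universal constant. Outside these cusps the metric changes by a factor $1+O(\ell^{-2})$, where $\ell$ is the infimum of the lengths, and this rate is always sharp. We also prove the corresponding drilling theorem, and show that there is no bilipschitz bound under the hypothesis of the $2\pi$ theorem.
\end{abstract}

\section{Introduction}

Thurston's Dehn surgery theorem \cite{Th} makes two assertions about a cusped hyperbolic 3-manifold of finite volume: its long Dehn fillings are hyperbolic, and away from the cusps their geometry is close to the original one. In this paper we prove both assertions for all complete, orientable hyperbolic 3-manifolds, with constants that depend neither on the manifold nor on the number of cusps filled.

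Fix a small constant $\mu$, and give each rank two cusp the horospherical neighborhood on whose boundary the shortest essential curve has length $\mu$. We measure slopes on this torus. Choose any collection of rank two cusps of $M$ and a slope on each, and let $\ell$ be the infimum of their lengths. Our main result, Theorem \ref{filling}, says that if $\ell$ exceeds a universal constant then the filled manifold has a complete hyperbolic metric with the same conformal boundary as $M$, and the two metrics are $(1+C\ell^{-2})$-bilipschitz on the whole complement of the chosen cusps. Nothing is assumed about the ends. The fundamental group may be infinitely generated, and infinitely many cusps may be filled. The estimate is sharp in every instance: no hyperbolic metric on the filling achieves $1+C^{-1}\ell^{-2}$.

Bromberg \cite{Br} extended Thurston's theorem to tame manifolds whose geometrically infinite ends are incompressible and have no accidental parabolics. His argument uses the representation variety, and the length required of the slopes depends on the manifold. Universal bounds come from the cone deformations of Hodgson and Kerckhoff \cite{HK1,HK2}, which Brock and Bromberg \cite{BB1} used to obtain bilipschitz estimates for geometrically finite manifolds. Futer, Purcell and Schleimer made these estimates effective \cite{FPS1} and, using the density and ending lamination theorems, extended them to the thick part of every tame manifold \cite{FPS2}. All of these bilipschitz estimates require the {\em sum} $\sum\hat L_i^{-2}$ to be small, where the $\hat L_i$ are the normalized lengths of the slopes, or require the total length of the core geodesics to be small. They therefore deteriorate as more cusps are filled. The 6-theorem for tame manifolds in \cite{FPS2} treats each slope separately, but it gives a hyperbolic structure without bilipschitz control.

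A second approach is to glue tubes into the cusps and perturb the result to an Einstein metric. It goes back to Tian \cite{Ti}, Anderson \cite{An} and Bamler \cite{Ba}. In this way Hamenst\"adt and J\"ackel \cite{HJ} fill arbitrarily many cusps of a finite volume manifold, provided the cusps are sparse: at most $me^{\kappa r}$ of them lie within distance $r$ of any point, with $\kappa<1$, and the required length depends on $m$ and $\kappa$. Theorem \ref{filling} needs no condition on a sum, no sparseness and no tameness.

We follow the second approach. The difficulty is that the linearized Einstein operator has no uniformly bounded inverse on bounded tensors. The energy of an infinitesimal deformation decays like $e^{-2r}$ with the distance from its source; this is the inflexibility phenomenon of McMullen \cite{Mc} and Brock and Bromberg \cite{BB2,BB3}. But volume can grow like $e^{2r}$, so the contributions of many sources need not be summable.

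The new observation is that the gluing takes place where the injectivity radius is bounded above and below, and that on such a set the integral of $e^{-2d(x,\cdot)}$ is always uniformly bounded. Roughly, each time a beam of minimizing geodesics from $x$ crosses the set, a definite fraction of it is lost to the cut locus. We prove a version of this that holds for nearly hyperbolic metrics. Combined with Koiso's Bochner formula \cite{Ko} and Agmon's weighted estimates \cite{Ag}, it bounds the inverse in the supremum norm, even in the thin part. Newton's method then gives a general perturbation theorem, Theorem \ref{stability}.

It is natural to hope that slopes could be measured on arbitrary disjoint horocusps, as in the $2\pi$ theorem of Gromov and Thurston (see \cite{BH}). We show that this is false: there is then no bilipschitz bound at all. Two things are not done here. Unlike those of \cite{FPS1,FPS2}, our constants are not explicit. We also treat only genuine fillings, and not the parameterization of incomplete structures by real Dehn filling coefficients found in \cite{Br,HK2}.

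In \S2 we review background. The volume estimate is proved in \S3, the linear estimate in \S4 and the perturbation theorem in \S5. In \S6 we describe the metrics on the torus ends and prove the lower bound. The filling and drilling theorems are in \S7, and the counterexample is in \S8.

\section{Preliminaries}

\subsection{Conventions}
Manifolds are connected, and a tilde denotes a lift to the universal cover. Metrics $g$ and $g'$ are {\em $K$-bilipschitz} if $K^{-2}g\le g'\le K^2g$. On functions $\Delta=\dv\nabla$. For a metric $g$ on a 3-manifold put
$$T=T(g)=\Ric(g)+2g.$$
The curvature tensor of $g$ differs from that of $\hthree$ by $O(|T|)$, so $g$ is hyperbolic if and only if $T=0$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Comparison geometry}\label{comparison}
Let $g$ be a complete $C^3$ metric with sectional curvatures in $[-1.21,-0.9]$. Let $v(x)=\vol B(x,1)$, and let $\rho(x)$ be the injectivity radius, which is half the length of the shortest essential loop through $x$. The Bishop--Gromov inequality gives $\vol B(x,r)\le Ce^{2.2r}v(x)$ for $r\ge1$. So $v(x)$ and $v(y)$ are comparable when $d(x,y)\le 1$, and
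\begin{equation}\label{BG}
\int_M e^{-3d(x,y)}\,dy\le Cv(x).
\end{equation}
If some point has $n$ lifts in $B(\tilde x,1)$, then every point of $B(x,1)$ has at least $n$ lifts in $B(\tilde x,3)$, so $nv(x)\le C$. Hence for $f\ge0$
\begin{equation}\label{lift}
\int_{B(\tilde x,1)}\tilde f\le \frac{C}{v(x)}\int_{B(x,1)}f.
\end{equation}

Let $\phi=d(x,\cdot)$. Its lift is locally the minimum of finitely many functions $d(\gamma\tilde x,\cdot)$. Therefore, as distributions,
$$\Delta\phi=H-\nu,$$
where $\nu\ge0$ is a measure on the cut locus and $H$ is the trace of the shape operator $S$ of the distance sphere. Along a minimizing geodesic $\alpha$ from $x$ to $y$, the Riccati equation for $S_1=S-\coth t$ reads $S_1'+(S+\coth t)S_1=O(|T|)$. Since $S\ge0$ we get $|S_1|'\le-|S_1|+C|T|$, and so
\begin{equation}\label{riccati}
|H-2\coth\phi|\le CT^*,\qquad T^*(y)=\int_0^{\phi(y)}e^{s-\phi(y)}|T|(\alpha(s))\,ds.
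\end{equation}
The same estimate holds for distance functions on $\tilde M$.

We use the Omori--Yau maximum principle in the following form. If $f$ is bounded and continuous, and is $C^2$ with $\Delta f\ge f$ wherever it is positive, then $f\le0$.

\subsection{The Einstein operator}
Let $\beta h=-\dv h+\frac12d\tr h$ be the Bianchi operator on symmetric 2-tensors, and let $L_g=\Delta_L+4$, where $\Delta_L$ is the Lichnerowicz Laplacian. We need the following standard formulas (see \cite{Be}). The Bianchi identity is $\beta T=0$. If $\dot g=h$ then
\begin{equation}\label{linearization}
\dot T=\tfrac12L_gh-\sym\nabla(\beta h).
\end{equation}
For a 1-form $\xi$ we have $2\beta(\sym\nabla\xi)=\nabla^*\nabla\xi-\Ric(\xi)$. Finally
$$L_gh=\nabla^*\nabla h-2h+2(\tr h)g+O(|T||h|).$$

If $h$ is traceless and compactly supported, integrating by parts and commuting derivatives gives
$$\int|\nabla h|^2=\int\tfrac12|\nabla_kh_{ij}-\nabla_ih_{kj}|^2+|\dv h|^2+(3+O(|T|))|h|^2.$$
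On multiples of $g$ the zeroth order term of $L_g$ is $4+O(|T|)$. So every compactly supported $h$ satisfies Koiso's inequality
\begin{equation}\label{koiso}
\int\langle L_gh,h\rangle\ge\int(1-C|T|)|h|^2.
\end{equation}

\subsection{Extension to the sphere at infinity}\label{extension}
Let $D$ be a locally $K$-bilipschitz map from a subset of $\hthree$ to $\hthree$. If $D$ is defined on $B(q,R)$, then lifting geodesic segments shows that it changes distances in $B(q,R/4K^2)$ by a factor at most $K$. By the local-to-global property of quasigeodesics there is an $R(K)$ such that $D$ is a quasi-isometric embedding, with constants depending only on $K$, on any convex set whose $R(K)$-neighborhood lies in the domain.

Suppose that $D$ is a quasi-isometric embedding on a half-space $\Pi$. Then it extends to a quasiconformal embedding of the open disk at infinity, with dilatation controlled by the quasi-isometry constants. As $D$ is a proper local homeomorphism, $D(\Pi)$ contains a half-space neighborhood of each point in the image of this disk. If the local bilipschitz constant tends to $1$ with the distance from $\partial\Pi$, the extension is conformal. Indeed, rescalings of $D$ at any point of the disk subconverge to isometries, along with their boundary values, so the linear dilatation is $1$ everywhere. See \cite{Va} for quasiconformal maps.

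\section{Volume growth}\label{volume}

In this section and the next two we fix $0<a\le1\le b$, and constants depend only on $a$ and $b$. We are given a complete smooth Riemannian 3-manifold $(M,\bar g)$ and a nonempty closed set $X\subset M$ such that:
\begin{enumerate}
\item[(A)] $|\nabla^jT(\bar g)|\le\epsilon$ for $0\le j\le4$.
\item[(B)] $T(\bar g)$ is supported in $X$, and the injectivity radius of $\bar g$ lies in $[a,b]$ on $X$.
\end{enumerate}
Here $\epsilon\le\epsilon_1$, where $\epsilon_1$ is a small constant that we will decrease finitely many times. The constants $C$ and $c$ will not depend on $\epsilon_1$.

By (A), the metric $\bar g$ is uniformly bounded in $C^4$ in normal coordinates on balls of fixed radius in $\tilde M$. For a tensor $S$ and $k\le3$, let $|S|_{k,y}$ be the $C^{k,1/2}$ norm of $\tilde S$ in such coordinates on $B(\tilde y,1)$. For a positive function $V$ put
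$$\|S\|_k=\sup_y|S|_{k,y},\qquad\|S\|_{k,V}=\sup_y\frac{|S|_{k,y}}{V(y)}.$$

The errors in our construction will not stay in $X$, but they will be dominated by the following function. Let $\psi=\max\{0,1-4d_{\bar g}(\cdot,X)/a\}$, and let $W$ be the solution of
$$W-\Delta_{\bar g}W=\psi,\qquad 0<W\le1,$$
obtained as the limit of Dirichlet solutions on an exhaustion. Comparison on balls in $\tilde M$ shows that $W\ge c$ within distance $5$ of $X$. Elsewhere $W$ is a positive solution of $\Delta_{\bar g}W=W$. The Harnack and Schauder estimates \cite{GT} therefore give $|W|_{2,y}\le CW(y)$, and $W(z)\le CW(y)$ when $d(y,z)\le1$.

Fix $\sigma\in(0,1]$ and put
$$V=W+\sigma,\qquad\lambda=2+\sigma/2.$$
No constant will depend on $\sigma$. We call a metric $g$ {\em admissible} if
$$\|g-\bar g\|_3\le\epsilon_1\quad\mbox{and}\quad|T(g)|\le\epsilon_1V.$$
Until the end of \S\ref{linear}, distances, volumes and derivatives refer to an admissible $g$. For small $\epsilon_1$ the results of \S\ref{comparison} apply, the support of $\psi$ lies in $X'=\{a/2<\rho<2b\}$, and
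\begin{equation}\label{LapW}
\tfrac12W-\psi\le\Delta W\le\tfrac32W.
\end{equation}

Fix $x\in M$ and let $\phi$ and $\nu$ be as in \S\ref{comparison}. The first lemma says that near a point of $X'$ there is a definite amount of cut locus, unless the geodesics from $x$ are heading toward larger injectivity radius. The proof uses an excess function, in the spirit of Abresch and Gromoll \cite{AG}.

\begin{lemma}\label{dichotomy}
Let $r=4b+1$. There are $c_0\in(0,1)$ and $R_1\ge r+1$ such that almost every $y\in X'$ with $\phi(y)\ge R_1$ satisfies
$$\langle\nabla\rho,\nabla\phi\rangle(y)\ge c_0\quad\mbox{or}\quad\nu(B(y,r))\ge c_0.$$
\end{lemma}

\pf Both $\rho$ and $\phi$ are 1-Lipschitz, and we may assume that they are differentiable at $y$. Choose lifts with $d(\tilde x,\tilde y)=\phi(y)$, and a deck transformation $\gamma$ that moves $\tilde y$ by $s=2\rho(y)\in(a,4b)$. Let $w_\pm$ be the unit vectors at $\tilde y$ pointing to $\gamma^{\pm1}\tilde y$. Since $2\tilde\rho\le d(\cdot,\gamma\,\cdot)$ with equality at $\tilde y$, we have $\nabla\rho=-\frac12(w_++w_-)$.

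Put $c_1=\frac12\tanh(a/4)$ and suppose that $\langle\nabla\rho,\nabla\phi\rangle<c_1$. Inverting $\gamma$ if necessary, we have $\langle w_+,\nabla\phi\rangle>-c_1$. Comparison with a triangle in curvature $-1/4$ gives
$$\frac{\cosh\frac12d(\tilde x,\gamma\tilde y)}{\cosh\frac12\phi(y)}\ge\cosh\frac s2-c_1\sinh\frac s2\ge1+c_1\sinh\frac a2,$$
where we used $\cosh t-1=\tanh(t/2)\sinh t$. The function
$$\ex=d(\tilde x,\cdot)-\tilde\phi$$
is nonnegative and 2-Lipschitz, and it vanishes at $\tilde y$. We have just shown that $\ex(\gamma\tilde y)\ge c_2$ for some $c_2=c_2(a)>0$. By (\ref{riccati}), on $B(\tilde y,r)$
$$|\Delta\ex-\tilde\nu|\le C(\epsilon_1+e^{-2R_1}).$$

We claim that $\tilde\nu(B(\tilde y,r))\ge c$ if $\epsilon_1$ is small and $R_1$ is large. If not, take a sequence of examples in which $\epsilon_1$, $1/R_1$ and this mass tend to $0$. The balls converge in $C^1$ to a ball in $\hthree$. The functions $\ex$ subconverge uniformly to a nonnegative harmonic function that vanishes at the center but not identically. This contradicts the strong maximum principle.

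Since $\rho(y)>a/2$, the projection of $B(\tilde y,r)$ to $M$ has bounded multiplicity. Hence $\nu(B(y,r))\ge c$. \done{dichotomy}

\begin{prop}\label{packing}
If $g$ is admissible then, for every $x\in M$,
$$\int_Me^{-\lambda d(x,y)}V(y)\,dy\le Cv(x).$$
\end{prop}

\pf We first truncate so that all integrals converge. Given $R>1$, let $p(t)=\sigma/2$ for $t<R$ and $p(t)=1$ for $t\ge R$. Put
$$G=\min\{\phi,1\}\exp\Big(-2\phi-\int_0^\phi p\Big),\qquad Z=G\nabla\phi,\qquad I=\int VG.$$
By (\ref{BG}), $I$ is finite. It is enough to show $I\le Cv(x)$ independently of $R$, since we can then let $R\to\infty$ and add the integral over $B(x,1)$.

Write $p$ for $p(\phi)$. Then $\nabla G=-(2+p)Z+\theta\nabla\phi$, where $0\le\theta\le1_{B(x,1)}$, and so
\begin{equation}\label{divergence}
-\dv Z=G\nu+pG-E,\qquad E=(H-2)G+\theta.
\end{equation}
Let $\cM=\int G\,d\nu+\int pG$ and $\cE=\int|E|$.

We begin with $\cE$. By (\ref{riccati}), $|E|\le C(e^{-3\phi}+T^*G)$. The part of $T^*$ coming from $s\le1$ is at most $Ce^{-\phi}$. For the rest use polar coordinates at $x$, with Jacobian $J$. Along a minimizing geodesic
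$$(GJ)(t)\le Ce^{0.2(t-s)}(GJ)(s)\qquad(1\le s\le t),$$
so exchanging the integrals in $s$ and $t$ bounds this part of $\int T^*G$ by $C\int|T|G$. With (\ref{BG}) and admissibility we obtain
\begin{equation}\label{error}
\cE\le Cv(x)+C\epsilon_1I.
\end{equation}

As $Z$ is integrable, testing (\ref{divergence}) against cutoff functions whose gradients tend to zero gives $\cM=\int E\le\cE$. In the same way every bounded Lipschitz function $\zeta$ satisfies
\begin{equation}\label{test}
\Big|\int\langle Z,\nabla\zeta\rangle\Big|\le2\cE\sup|\zeta|.
\end{equation}

We apply this first to $\zeta=\min\{\max\{\rho,a/2\},2b\}$. Almost everywhere, $\nabla\zeta$ equals $\nabla\rho$ on $X'$ and vanishes off $X'$. Let $Y$ be the set of points with $\phi\ge R_1$ and $\nu(B(\cdot,r))\ge c_0$. Lemma \ref{dichotomy} gives
$$c_0\int_{X'}G\le\int\langle Z,\nabla\zeta\rangle+2\int_YG+2\vol B(x,R_1).$$
For $y\in Y$ the values of $G$ on $B(y,r)$ are comparable, so
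$$\int_YG\le c_0^{-1}\int_YG(y)\,\nu(B(y,r))\,dy\le C\int G\,d\nu\le C\cM.$$
Therefore $\int\psi G\le C(\cE+v(x))$.

Next we use (\ref{LapW}) and apply (\ref{test}) to $\zeta=W$:
\begin{align*}
\frac12\int WG&\le\int\psi G-\int\langle\nabla G,\nabla W\rangle\\
&\le\int\psi G+2\int\langle Z,\nabla W\rangle+C\int pG+Cv(x)\le C(\cE+v(x)).
\end{align*}
Finally $\sigma\int G\le2\cM\le 2\cE$. Adding these estimates and using (\ref{error}) gives $I\le Cv(x)+C\epsilon_1I$. For small $\epsilon_1$ the last term can be absorbed. \done{packing}

\section{Infinitesimal deformations}\label{linear}

We now invert $L_g+\sigma$ with a bound independent of $\sigma$. By (\ref{koiso}), a weighted energy estimate can afford a weight with logarithmic gradient up to about $2$. We need a weight with some room to spare wherever $V$ is large. It is given by a Neumann series, as in Khas'minskii's lemma \cite{Kh}.

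\begin{lemma}\label{weight}
For every $x\in M$ there is a positive, locally Lipschitz function $u$ such that $\int uV\le C$ and, almost everywhere,
$$\frac{|\nabla u|^2}{4u}\le(1+\sigma)u-\frac{1_{B(x,1)}}{v(x)}-cVu.$$
\end{lemma}

\pf Let $k(z,y)=v(z)^{-1}\exp(-\lambda\max\{d(z,y)-1,0\})$. By Proposition \ref{packing} there is a constant $A$ with $\int k(z,y)V(y)\,dy\le A$ for all $z$. Put $\kappa=1/(2A)$ and
$$u_0=k(x,\cdot),\qquad u_{n+1}=\int k(z,\cdot)V(z)u_n(z)\,dz,\qquad u=\sum_{n\ge0}\kappa^nu_n.$$
Then $\int u_nV\le A^{n+1}$, so $\int uV\le2A$. Moreover $u=\int k(z,\cdot)\,dm(z)$, where $m$ is the sum of a unit mass at $x$ and the measure $\kappa Vu\,dz$. In particular $\log u$ is $\lambda$-Lipschitz.

Since $k(z,\cdot)$ is constant on $B(z,1)$, we have the better bound
$$|\nabla u|\le\lambda(u-q),\qquad q(y)=\int_{B(y,1)}\frac{dm(z)}{v(z)}\le u(y).$$
Each of $u$, $V$ and $v$ has comparable values on $B(y,1)$, so $q\ge v(x)^{-1}1_{B(x,1)}+cVu$. As $\lambda^2/4\le1+\sigma$, we conclude that $|\nabla u|^2/4u\le(1+\sigma)(u-q)\le(1+\sigma)u-q$. \done{weight}

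By a {\em half-space} in $M-X$ we mean a subset $\Pi$ on which $\bar g$ is isometric to a half-space of $\hthree$. We write $\delta$ for the $\bar g$-distance to its bounding plane.

\begin{prop}\label{inverse}
If $g$ is admissible, then $L_g+\sigma$ is an isomorphism from the symmetric tensors with $\|\cdot\|_3<\infty$ to those with $\|\cdot\|_1<\infty$. If $(L_g+\sigma)h=f$ then
$$\|h\|_3\le C\|f\|_{1,V},$$
and $|h|\le Ce^{-\delta/8}\|f\|_{1,W}$ on every half-space in $M-X$.
\end{prop}

\pf Let $\cQ$ be the bilinear form of $L_g+\sigma$. For $w$ locally Lipschitz and $h\in H^1$, one of them compactly supported, (\ref{koiso}) gives
\begin{equation}\label{agmon}
\begin{split}
\cQ(h,w^2h)&=\cQ(wh,wh)-\int|\nabla w|^2|h|^2\\
&\ge\int\big((1+\sigma-C|T|)w^2-|\nabla w|^2\big)|h|^2.
\end{split}
\end{equation}

Suppose $\|f\|_{1,V}\le1$. The form $\cQ$ is coercive, so we can solve the Dirichlet problem $(L_g+\sigma)h_j=f$ on each domain of a compact exhaustion of $M$. Extend $h_j$ by zero. Fix $x$ and apply (\ref{agmon}) with $w^2=u$, the function of Lemma \ref{weight}. As $|T|\le\epsilon_1V$, for small $\epsilon_1$ we get
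$$\frac1{v(x)}\int_{B(x,1)}|h_j|^2+c\int uV|h_j|^2\le C\int uV|h_j|\le c\int uV|h_j|^2+C\int uV.$$
Hence
\begin{equation}\label{average}
\frac1{v(x)}\int_{B(x,1)}|h_j|^2\le C\qquad\mbox{for all }x\in M.
\end{equation}
By (\ref{lift}) and interior estimates in $\tilde M$, a subsequence converges to a solution $h$ with $\|h\|_3\le C$. Since $V\ge\sigma$, this also proves surjectivity.

For injectivity, suppose that $h$ is bounded and $(L_g+\sigma)h=0$. Use $w=\chi_n\sqrt u$ in (\ref{agmon}), where the $\chi_n$ are cutoff functions increasing to $1$ with $|\nabla\chi_n|\le1/n$. The extra terms are at most $Cn^{-1}\sup|h|^2\int u$, and $\int u\le C/\sigma$. Letting $n\to\infty$ shows that $h=0$ on $B(x,1)$.

Now let $\Pi$ be a half-space in $M-X$ and suppose $\|f\|_{1,W}\le1$. On $\Pi$ the function $\sech^2\delta$ is superharmonic for $\bar g$, and $\psi=0$ where $\delta\ge1$. The maximum principle gives $W\le Ce^{-2\delta}$ on $\Pi$. Take $x\in\Pi$ with $\delta(x)\ge3$, and let $\bar d$ be the hyperbolic distance from $x$ in $\Pi$. Apply (\ref{agmon}) to $h_j$ with $w=\min\{\delta,1\}e^{-3\bar d/4}$, extended by zero. Where $\delta>1$ we have $|\nabla w|^2\le0.7w^2$, and where $\delta\le1$ we can use (\ref{average}). Thus
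$$\int w^2|h_j|^2\le C\int_\Pi e^{-3\bar d/2}\big(|f|^2+1_{\{\delta\le1\}}|h_j|^2\big)\le C\int_\Pi e^{-3\bar d/2-4\delta}.$$
Let $(s,\vartheta)$ be polar coordinates on $\partial\Pi$ centered at the projection of $x$. The volume form of $\Pi$ is $\cosh^2\delta\sinh s\,d\delta\,ds\,d\vartheta$, and $\frac32\bar d\ge\frac54s+\frac14(\delta(x)-\delta)$. So the last integral is at most $Ce^{-\delta(x)/4}$, and interior estimates give $|h(x)|\le Ce^{-\delta(x)/8}$. Points with $\delta<3$ are covered by the first estimate. \done{inverse}

The corresponding estimate for 1-forms needs only the maximum principle.

\begin{lemma}\label{forms}
If $g$ is admissible and $\xi$ is a 1-form with $\|\xi\|_2<\infty$, then
$$\|\xi\|_{2,V}\le C\|(\nabla^*\nabla-\Ric+\sigma)\xi\|_{0,V}.$$
\end{lemma}

\pf Suppose that $|(\nabla^*\nabla-\Ric+\sigma)\xi|\le V$. Since $-\Ric\ge\frac74$, we have $\Delta|\xi|\ge\frac74|\xi|-V$ wherever $\xi\ne0$. By (\ref{LapW}), $\Delta V\le\frac32V$. So
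$$\Delta(|\xi|-4V)\ge\tfrac74(|\xi|-4V)$$
wherever $\xi\neq0$, and the maximum principle gives $|\xi|\le4V$. The lemma now follows from the Schauder estimates. \done{forms}

\section{Nearly hyperbolic metrics}

We solve $T=0$ by a form of Newton's method. The usual quadratic error is spread over the whole manifold and is not dominated by $W$. We therefore replace each step by a flow, in which the linear operator is always that of the current metric.

\begin{lemma}\label{newton}
There is an $\eta_0>0$ with the following property. Suppose that $\|g_0-\bar g\|_3\le\epsilon_1/2$ and $\|T(g_0)\|_{1,W}\le\eta\le\eta_0$. Then there is a metric $g_1$ with
$$\|g_1-g_0\|_3\le C\eta,\qquad\|T(g_1)\|_{1,W}\le C\eta^2,$$
and $|g_1-g_0|\le C\eta e^{-\delta/8}$ on every half-space in $M-X$.
\end{lemma}

\pf Fix $\sigma\in(0,1]$, write $T_t=T(g_t)$, and consider the equation
$$\dot g_t=h_t=-2(L_{g_t}+\sigma)^{-1}T_0.$$
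By Proposition \ref{inverse}, the right side is a smooth vector field on a $\|\cdot\|_3$-neighborhood of the admissible metrics. So a solution exists for a short time, and it can be continued past any time at which it is admissible.

Let $B$ be a constant to be chosen. Consider an initial subinterval of $[0,1]$ on which $g_t$ is admissible and $\|T_t\|_{1,V}\le B\eta$. There $\|h_t\|_3\le C\eta$, and so $\|g_t-g_0\|_3\le C\eta$. With $\xi_t=\beta_{g_t}h_t$, equation (\ref{linearization}) becomes
\begin{equation}\label{evolution}
\dot T_t=-T_0-\tfrac\sigma2h_t-\sym\nabla\xi_t.
\end{equation}
Differentiating the Bianchi identity $\beta_{g_t}T_t=0$ shows that $\beta_{g_t}\dot T_t$ is a sum of contractions of $h_t\otimes\nabla T_t$ and $\nabla h_t\otimes T_t$. We write these with a $*$. Applying $\beta_{g_t}$ to (\ref{evolution}) gives
$$(\nabla^*\nabla-\Ric+\sigma)\xi_t=-2\beta_{g_t}T_0+h_t*\nabla T_t+\nabla h_t*T_t.$$
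As $\beta_{g_t}T_0=(\beta_{g_t}-\beta_{g_0})T_0$, the right side has $\|\cdot\|_{0,V}$ norm at most $C(1+B)\eta^2$. By Lemma \ref{forms} the same bound holds for $\|\xi_t\|_{2,V}$. Integrating (\ref{evolution}) we find
\begin{equation}\label{integrated}
|T_t-(1-t)T_0|_{1,y}\le C\sigma\eta+C(1+B)\eta^2V(y).
\end{equation}

Since $\sigma\le V$, it follows that $\|T_t\|_{1,V}\le C_1\eta+C(1+B)\eta^2$, with $C_1\ge1$ independent of $B$. Take $B=2C_1$ and then $\eta_0$ small. The bound $\|T_t\|_{1,V}\le B\eta$ and both conditions for admissibility then hold strictly. These quantities are continuous in $t$ because $V\ge\sigma$. Hence the solution exists, with the same estimates, up to $t=1$.

The metric at time $1$ satisfies the two required bounds on $g_1-g_0$ by Proposition \ref{inverse}. By (\ref{integrated}) it also satisfies $|T|_{1,y}\le C\eta^2W(y)+C\sigma\eta$. Let $\sigma\to0$ and take $g_1$ to be a subsequential limit in $C^3_{\rm loc}$. The H\"older bounds pass to the limit. \done{newton}

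\begin{theorem}\label{stability}
Given $0<a\le1\le b$ there are $\epsilon_0>0$ and $C$ such that the following holds. If $(M,\bar g)$ is a complete Riemannian 3-manifold satisfying {\rm(A)} and {\rm(B)} with $\epsilon\le\epsilon_0$, then $M$ has a complete hyperbolic metric $g'$ with
$$\|g'-\bar g\|_3\le C\epsilon.$$
Furthermore $|g'-\bar g|\le C\epsilon e^{-\delta/8}$ on every half-space in $M-X$.
\end{theorem}

\pf Since $W\ge c$ near $X$, we have $\|T(\bar g)\|_{1,W}\le C_2\epsilon$. For small $\epsilon_0$ we can apply Lemma \ref{newton} repeatedly, with $\eta=2^{-n}C_2\epsilon$ at the $n$-th step. The changes in the metric sum to at most $C\epsilon\le\epsilon_1/2$, so its hypotheses persist. The limit $g'$ satisfies both estimates and has $T(g')=0$. It is complete because it is bilipschitz to $\bar g$. \done{stability}

{\bf Remark.} The set $X$ may be all of $M$. Thus, when the injectivity radius is bounded above and below, no integral condition on $T$ of the kind used in \cite{Ti,HJ} is needed. Some restriction on $T$ in the thin part is necessary, by the examples in \cite{HJ}.

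\section{Torus ends}\label{ends}

From now on hyperbolic manifolds are orientable and constants are universal. Fix $\mu\le1/10$ such that $3\mu$ is less than the Margulis constant.

Let $\Lambda$ be a lattice in the Euclidean $(x,y)$-plane whose shortest nonzero vector has length $\mu$. Given $R\ge4$ and a function $\chi(r)$ with values in $[0,1]$, consider on $(\reals^2/\Lambda)\times\{r\le1\}$ the metric
$$g_\chi=dr^2+(e^r-\chi e^{-2R-r})^2dx^2+(e^r+\chi e^{-2R-r})^2dy^2.$$
If $\chi\equiv0$ this is a rank two cusp. If $\chi\equiv1$ we restrict to $r\ge-R$, and the substitution $\theta=2e^{-R}x$, $z=2e^{-R}y$ gives
$$dr^2+\sinh^2(r+R)\,d\theta^2+\cosh^2(r+R)\,dz^2.$$
When $(\pi e^R,0)$ is a primitive vector of $\Lambda$, this is a smooth hyperbolic tube with that vector as meridian. If $\Lambda$ has covolume $A$, the core has length
\begin{equation}\label{core}
2Ae^{-2R}/\pi,\qquad\mbox{where }A\ge\tfrac{\sqrt3}2\mu^2.
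\end{equation}

Every rank two cusp of a complete hyperbolic manifold has this form, with $\chi\equiv0$. We call $U=\{r<0\}$ its {\em standard neighborhood}, and we let $\ell(s)$ be the length of a slope $s$ on $\partial U$. The normalized length is $\hat L(s)=\ell(s)/\sqrt A$, so $\ell(s)\ge\frac9{10}\mu\hat L(s)$.

Every sufficiently short primitive closed geodesic also has a tube of this form. Indeed, the lattice of $(\theta,z)$-translations is given, $\Lambda$ is its dilate by $e^R/2$, and there is a unique $R$ for which the shortest vector of $\Lambda$ has length $\mu$. By (\ref{core}), $e^{-2R}$ is at most a constant times the length of the geodesic.

In both cases the shortest vector of $\Lambda$ gives an essential loop of length less than $3\mu$ through each point with $r\le1$. By the Margulis lemma the regions $\{r\le1\}$ are embedded and pairwise disjoint.

Fix a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ for $r\le-1$ and to $0$ for $r\ge0$. Using $g_{\chi_0}$ we can replace a cusp by a tube. Using $g_{1-\chi_0}$ we can replace a tube by a cusp. We call either operation a {\em surgery} of radius $R$.

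\begin{prop}\label{surgery}
Let $(M',\bar g)$ be obtained from a complete hyperbolic manifold $(M,g)$ by any collection of surgeries, each of radius at least $R$. If $R$ exceeds a universal constant, then $M'$ has a complete hyperbolic metric $g'$ with $\|g'-\bar g\|_3\le Ce^{-2R}$. The identity map outside the regions $\{r\le0\}$ extends to a conformal isomorphism between the conformal boundaries of $(M,g)$ and $(M',g')$.
\end{prop}

\pf The modified regions have disjoint unit neighborhoods, so $\bar g$ is complete and the union $X$ of the collars $\{-1\le r\le0\}$ is closed. The metric is hyperbolic off $X$, and (A) holds with $\epsilon=Ce^{-2R}$.

A loop of length less than $\mu/10$ through a point of $X$ stays in $\{-2\le r\le1\}$ and is null-homotopic there. On the other hand, each region $\{r\le0\}$ is locally convex in a negatively curved manifold, and so is $\pi_1$-injective. The shortest vector of $\Lambda$ is not a multiple of the meridian, so the injectivity radius is at most $\mu$ throughout $\{r\le0\}$. Thus (B) holds with $a=\mu/20$ and $b=1$, and Theorem \ref{stability} provides $g'$.

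A point of the conformal boundary of $M$ has an embedded half-space neighborhood $\Pi$ on which the injectivity radius exceeds $1$. This misses the modified regions, so it is a half-space in $M'-X$, and it lifts to a convex subset of $(\tilde M',\bar g)$. The developing map of $g'$ is therefore a quasi-isometric embedding on $\Pi$. By Theorem \ref{stability} its local bilipschitz constant tends to $1$ as $\delta\to\infty$. By \S\ref{extension} it extends conformally to the disk at infinity, and the image of $\Pi$ is a neighborhood of the image of the disk. Since $\Pi$ embeds in $M'$, and disjoint half-spaces have disjoint images, we obtain an injective conformal map of conformal boundaries.

Conversely, a point of the conformal boundary of $g'$ has an embedded half-space neighborhood that misses the modified regions. By the Morse lemma, the $\bar g$-geodesics joining points of a smaller half-space stay in this one, so they are geodesics of $M$. The developing map of $g$ is then a quasi-isometric embedding on the smaller half-space, and its extension is the inverse map. \done{surgery}

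The next result shows that the estimate cannot be improved.

\begin{prop}\label{lower}
Let $s$ be a slope with $\ell(s)\ge1$ on a cusp $(\{r\le1\},g)$. Let $g'$ be a hyperbolic metric on the collar $\{0\le r\le1\}$ that is $(1+\eta)$-bilipschitz to $g$ and has trivial holonomy along $s$. Then $\eta\ge c\,\ell(s)^{-2}$.
\end{prop}

\pf We may assume that $\eta$ is small. Lift the collar to the slab of heights $[e^{-1/2},e^{1/2}]$ in the upper half-space, so that $s$ acts by $z\mapsto z+\ell'$ with $\ell'=e^{1/2}\ell(s)$. Let $n=\lceil100\ell'\rceil$, let $\tau(z)=z+\ell'/n$, and let $B$ be the ball of radius $1/10$ about $(0,1)$. The developing map $D$ of $g'$ satisfies $D\tau^n=D$.

By \S\ref{extension}, $D\tau^j$ changes distances in $B$ by $O(\eta)$. It is therefore within $C\eta$ of an isometry $A_j$ on $B$ (compare \cite{Jo}). To see this, work in the hyperboloid model and fix four points of $B$ that form a basis. Their Gram matrix changes by $O(\eta)$, and any other point is determined linearly by its inner products with them.

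We may take $A_n=A_0$. On the concentric ball of radius $1/20$, both $A_{j+1}$ and $A_j\tau$ are within $C\eta$ of $D\tau^{j+1}$. So $A_j^{-1}A_{j+1}=\tau(I+O(\eta))$ in $PSL_2\cx$. The product of these $n$ elements is the identity. After conjugating by $z\mapsto z/\ell'$, each factor has the form
$$\begin{pmatrix}1&1/n\\0&1\end{pmatrix}(I+O(\eta\ell')).$$
If $n\eta\ell'\le1$, the product is within $Cn\eta\ell'$ of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. As it equals $\pm I$, we must have $n\eta\ell'\ge c$. \done{lower}

\section{The Dehn filling theorems}

Let $\{U_i\}$ be the standard neighborhoods of a nonempty collection of rank two cusps of $M$, and let $\bs=(s_i)$ be a choice of slope on each. Let $N=M-\bigcup U_i$. The {\em Dehn filling} $M(\bs)$ is obtained from $N$ by attaching a solid torus with meridian $s_i$ to each $\partial U_i$.

\begin{theorem}\label{filling}
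There are universal constants $\ell_0$ and $C$ with the following property. Let $(M,g)$ be any complete, orientable hyperbolic 3-manifold, and let $\bs$ be a choice of slopes on any collection of its rank two cusps with
$$\ell=\inf_i\ell(s_i)\ge\ell_0.$$
Then $M(\bs)$ has a complete hyperbolic metric $g'$ such that:
\begin{enumerate}
\item On all of $N$ the metrics $g$ and $g'$ are $(1+C\ell^{-2})$-bilipschitz, and $g'-g$ has $C^3$ norm at most $C\ell^{-2}$.
\item The core of the $i$-th solid torus is isotopic to a closed geodesic of length $2\pi\hat L(s_i)^{-2}(1+O(\ell^{-2}))$.
\item The inclusion of $N$ identifies the conformal boundaries of $M$ and $M(\bs)$. If $\pi_1(M)$ is finitely generated, the two manifolds have the same end-invariants.
\end{enumerate}
On the other hand, no hyperbolic metric on $M(\bs)$ is $(1+C^{-1}\ell^{-2})$-bilipschitz to $g$ on $N$.
\end{theorem}

\pf In the $i$-th cusp choose the $x$-axis parallel to $s_i$, and perform the surgery whose radius satisfies $\pi e^{R_i}=\ell(s_i)$. The result is a metric $\bar g$ on $M(\bs)$ that equals $g$ on $N$. Proposition \ref{surgery} gives $g'$, together with (1) and the first part of (3).

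Each core is a $\bar g$-geodesic, of length $2\pi\hat L(s_i)^{-2}$ by (\ref{core}). For $g'$ it has geodesic curvature $O(\ell^{-2})$, so it is $C^1$-close to a closed geodesic. This geodesic crosses each meridian disk once and transversely, and hence is isotopic to the core within the solid torus. The two curves minimize length in the same homotopy class for $(1+C\ell^{-2})$-bilipschitz metrics. This proves (2).

If $\pi_1(M)$ is finitely generated there are only finitely many rank two cusps, and the inclusion of $N$ is a bilipschitz homeomorphism between neighborhoods of the remaining ends. Rank one cusps and ending laminations are determined by the sequences of simple closed curves that exit an end with length tending to zero or with bounded length. So they are unchanged.

The last statement is Proposition \ref{lower}, applied to each cusp. \done{filling}

The number of slopes excluded on each cusp is bounded by a universal constant, since the points of $\Lambda$ are $\mu$-separated. Also $N$ carries the fundamental group of $M$. So by (1), for fixed $M$ the holonomy representations of the fillings converge to that of $M$, up to conjugation, as $\ell\to\infty$.

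The same argument gives the drilling theorem of \cite{BB1,FPS2} with the total length replaced by the length of the longest component.

\begin{theorem}\label{drilling}
There are universal constants $l_0>0$ and $C$ with the following property. Let $M$ be any complete, orientable hyperbolic 3-manifold, and let $\Sigma$ be any collection of primitive closed geodesics, each of length at most $l\le l_0$. Then $M-\Sigma$ has a complete hyperbolic metric with a rank two cusp at each component of $\Sigma$ and the same conformal boundary as $M$. Outside the $3\mu$-thin tubes about $\Sigma$ it is $(1+Cl)$-bilipschitz to the metric of $M$.
\end{theorem}

\pf By (\ref{core}), each of the tubes of \S\ref{ends} has $e^{-2R}\le Cl$. Replace them by cusps and apply Proposition \ref{surgery}. The new ends are bilipschitz to rank two cusps, and so are rank two cusps. \done{drilling}

\section{Large horocusps}

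Suppose that the slopes have length at least $\ell$ on some family of disjoint embedded horocusps, possibly much larger than the standard ones. Gluing tubes into these horocusps still gives a metric with curvature $-1+O(\ell^{-2})$. We show that it can be arbitrarily far from every hyperbolic metric.

\begin{theorem}\label{counter}
For all $K,\ell>1$ there are a geometrically finite hyperbolic 3-manifold $(M,g)$, disjoint embedded rank two horocusps in $M$, and slopes $\bs$ of length $\ell$ on their boundaries, such that no complete hyperbolic metric on $M(\bs)$ is $K$-bilipschitz to $g$ outside the horocusps.
\end{theorem}

\pf Let $t<1/2$ and $r_0$ be small positive numbers, and let $A=\{1<|z|<2\}$. For $p\in A$ and $r\le r_0$ use the coordinate
$$w=\frac{irp}{|p|(z-p)}.$$
Reflection in the line through $0$ and $p$ is $w\mapsto-\bar w$. Let $G$ be the group generated by $w+2$ and $w+2i/t$. Define a {\em tile}
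$$\Theta=\{|\Re w|\ge1\}\cup\{|z-p|\le2tr\}.$$
It is the union of two tangent disks of diameter $r$ and a small disk about their point of tangency. It contains the exterior of the fundamental rectangle $\{|\Re w|\le1,\ |\Im w|\le1/t\}$ of $G$. Let $\hat\Theta$ be the union of the half-balls over the three disks. Let $O$ be the horoball at $p$ on whose boundary $w+2$ has length $\ell$; its Euclidean diameter is $\ell r/2$. The closure $\cT$ of $\hat\Theta\cup O$ lies within Euclidean distance $\ell r$ of $p$ and meets $\cx$ only in $\Theta$.

We choose finitely many tiles $\Theta_j\subset A$ such that the $\cT_j$ are disjoint and the uncovered part of $A$ has area less than $t$. Suppose some tiles have been chosen. Take a finite union of closed squares in the uncovered part with at least half its area, and place new tiles at the points of a grid of spacing $3\ell r$ in these squares. For small $r$ the sets $\cT_j$ remain disjoint, and the new tiles occupy a fraction at least $c\ell^{-2}$ of the uncovered part. Finitely many repetitions suffice.

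Each nontrivial element of $G_j$ maps the complement of $\hat\Theta_j$ into $\hat\Theta_j$. By Klein's combination theorem \cite{Ma}, the $G_j$ generate a discrete free product $\Gamma$, with the intersection of their rectangular columns as a fundamental polyhedron. Let $M=\hthree/\Gamma$. A nontrivial reduced word that begins in $G_m$ and does not end in $G_j$ maps $O_j$ into $\hat\Theta_m$, which misses $O_k$ for $k\ne m$. It follows that the $O_j$ project to disjoint embedded horocusps, and that all their translates lie in $\bigcup\cT_j$. Let $s_j$ be the slope $w_j+2$.

Suppose that a complete hyperbolic metric on $M(\bs)$ is $K$-bilipschitz to $g$ outside the horocusps. Let $D$ be its developing map, defined on the complement of the horoballs. Then $Ds_j=D$ for every $j$. By \S\ref{extension}, $D$ extends to a locally $K'$-quasiconformal map on the domain of discontinuity, where $K'$ depends only on $K$. Let
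$$P=\bigcap_j\{|\Re w_j|\le1,\ |\Im w_j|<1/t\},$$
and let $P'$ be obtained from $P$ by gluing each pair of sides $\Re w_j=\pm1$ with $s_j$. This is an open subset of the conformal boundary of $M$, and the extension of $D$ descends to a map $F:P'\to\hat\cx$. The map $F$ is injective, because distinct points of $P'$ have disjoint half-space neighborhoods in $M$ that miss the horocusps and hence remain disjoint in $M(\bs)$.

Let $E_1=\{|z|\le1/2\}$ and $E_2=\{|z|\ge4\}\cup\{\infty\}$. For small $r_0$, the convex hull of $E_1\cup E_2$ is at distance at least $R(K)$ from all the horoballs. So $F$ distorts cross-ratios on $E_1\cup E_2$ by an amount depending only on $K$. After a M\"obius normalization, both continua $F(E_1)$ and $F(E_2)$ have spherical diameter at least $c(K)$. By the standard capacity estimate \cite{Va}, a continuous function on $\hat\cx$ that equals $1$ on $F(E_1)$ and $2$ on $F(E_2)$ has Dirichlet energy at least $c'(K)>0$.

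We construct such a function with small energy. Start with $u=\min\{\max\{|z|,1\},2\}$. On each disk $|z-p_j|\le2tr_j$ replace it by
$$|p_j|+\chi\Big(\frac{|z-p_j|}{tr_j}\Big)(|z|-|p_j|),$$
where $\chi$ is a fixed cutoff equal to $0$ on $[0,3/2]$ and to $1$ at $2$. Then $|du|\le C$. On $\Theta_j$ the function is invariant under $w_j\mapsto-\bar w_j$, and this reflection agrees with $s_j$ on the side $\Re w_j=-1$. So $u$ descends to $P'$. It is constant near each end of $P'$, since the sides $\Im w_j=\pm1/t$ lie in $|z-p_j|\le tr_j$. The tiles are disjoint, so $\sum r_j^2\le C$ and
$$\int_P|du|^2\le C\operatorname{area}(P\cap A)\le C\Big(t+\sum_jt^2r_j^2\Big)\le Ct.$$
Extend $u\circ F^{-1}$ by constants over the components of $\hat\cx-F(P')$. The result has energy at most $CK't$, which is a contradiction when $t$ is small. \done{counter}

We end with a question. For tame manifolds, slopes longer than $6$ on disjoint horocusps always give a hyperbolic filling \cite{FPS2}. Is this true for every complete hyperbolic 3-manifold? By Theorem \ref{counter}, a proof cannot proceed through a uniform bilipschitz comparison with the original metric.

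\end{document}
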